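\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{{\mathsf T}}
\DeclareMathOperator{\piv}{piv}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[Persistent Homology over All Fields]{Computing Persistent Homology over All Coefficient Fields Faster than Matrix Multiplication}
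\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a Monte Carlo algorithm that computes the persistence diagrams of a filtered simplicial complex with $m$ simplices over all coefficient fields at once. It uses $O(m^{\theta+\varepsilon})$ bit operations for any $\varepsilon>0$, where $\theta=\omega-(\omega-2)^3/(\omega-1)^2$ and $\omega$ is an exponent of matrix multiplication. Thus $\theta<\omega$ whenever $\omega>2$. The best previous bound for all fields was cubic. The algorithm needs no list of primes, no bound on the torsion or on the dimension, and no integer factorization. Within the same time we obtain the determinant and the Smith form of a sparse integer matrix, and hence the integral homology of the complex.
\end{abstract}

\maketitle

\section{Introduction}

The persistence diagram of a filtered complex depends on the characteristic of the coefficient field. This dependence reflects torsion in integral homology, and a comparison of the diagrams reveals the prime divisors of the torsion coefficients at every scale. The relevant primes are not known in advance. For a complex with $m$ simplices they can be numerous, and exponentially large in $m$.

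Boissonnat and Maria~\cite{BM} compute the diagrams for a given list of $r$ primes in time
\[
O\big(\,[\,r\,(P_r-P_\F)+P_r^3\,]\,\mathsf A_r\big).
\]
Here $P_\F=\Theta(m)$ is the size of one diagram, $P_r\ge P_\F$ counts the distinct pairs in the $r$ diagrams, and $\mathsf A_r$ is the cost of arithmetic modulo the product of the primes.

We show that the diagrams for \emph{all} primes can be computed in $O(m^{\theta+\varepsilon})$ bit operations, where
\begin{equation}\label{eq:theta}
\theta=\omega-\frac{(\omega-2)^3}{(\omega-1)^2}.
\end{equation}
Classical matrix multiplication gives $\theta=2.75$. The bound $\omega<2.371339$ of~\cite{ADV} gives $\theta<2.345$, and the bound $9/4$ announced in~\cite{OAI} gives $\theta=2.24$. Unless the exponent of matrix multiplication is $2$, all the diagrams together cost polynomially less than one product of $m\times m$ matrices.

The method has two parts. First, we carry out block Gaussian elimination on the boundary matrix exactly, over $\Q$. After a random perturbation of small rank, the inverse of a sparse matrix is, up to a scalar, an integer matrix plus a matrix of logarithmic rank. Knowing the second term lets us solve linear systems exactly and quickly, and this in turn yields the same decomposition for the next block. Second, the elimination modulo a prime $p$ differs from the rational one by a correction of some rank $w(p)$, and $\sum_p w(p)\log p$ is almost linear in $m$ for each block. We compute only these corrections, for all primes together.

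Persistence over one field can be computed in $O(m^\omega)$ field operations~\cite{MMS}. Obayashi and Yoshiwaki~\cite{OY} characterize and test independence of the field, and Morozov's software~\cite{Mor} computes the diagrams over all fields. The closest work is that of Dey and Tinarrage~\cite{DT}, who solve the all-fields problem in cubic time for complexes of fixed dimension. As they do, we augment the boundary matrix by an identity block and correct a rational reduction at the exceptional primes. As in~\cite{BM}, we treat many primes together by Chinese remaindering.

On the algebraic side, we rely on the sparse solver of Eberly, Giesbrecht, Giorgi, Storjohann and Villard~\cite{EGGSV}. Giesbrecht~\cite{Gie26} recently used it to compute sparse Smith forms modulo $p^2$ faster than matrix multiplication. Over $\Z$, the exponents we know of for the sparse determinant are $\omega$~\cite{Sto} and $3-1/\omega$~\cite{EGGSV}. Controlling invariant factors by perturbations of small rank is an idea of Eberly, Giesbrecht and Villard~\cite{EGV}. Our compact representations are relatives of the outer product adjoint formula and of partial linearization; see~\cite{BLS}.

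\section{Background}

\subsection{Persistent Homology with Field Coefficients}

We write $[j]=\{1,\dots,j\}$ and $(a,b]=[b]\setminus[a]$. The submatrix of $X$ with rows $I$ and columns $J$ is $X[I,J]$, and $\|X\|$ is the operator norm.

Let $X$ be a matrix over a field, with a total order $\prec$ on its rows. Its \emph{pivot set} $\piv X$ consists of the rows that are not linear combinations of earlier rows. Equivalently, it is the set of first nonzero positions of the nonzero vectors in the column space. Deleting rows outside $\piv X$ does not change it.

\begin{lemma}\label{lem:piv}
Let $J\subseteq\piv X$, and let the columns of $K$ be a basis of the kernel of $X[J,\cdot\,]$. Then $\piv(XK)=\piv X\setminus J$.
\end{lemma}

\begin{proof}
The column space has a basis $(x_i)_{i\in\piv X}$ in which $x_i$ starts at row $i$ and vanishes on the other pivot rows. Its vectors that vanish on $J$ are spanned by the $x_i$ with $i\notin J$.
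\end{proof}

Let $\K$ be a simplicial complex filtered by inserting its $m$ simplices one at a time, and let $\partial$ be its $m\times m$ boundary matrix. Each column has $O(\log m)$ nonzero entries. Order the rows from bottom to top. Over a field, $(i,j)$ is a persistence pair exactly when row $i$ is a pivot of the first $j$ columns of $\partial$ but not of the first $j-1$~\cite[Chapter VII]{EH}. The unpaired indices are the births of the infinite intervals. The pairs depend only on the characteristic. We write $\cP_p$ for the set of pairs over $\F_p$, and $\cP_0$ for the set over $\Q$.

\subsection{Arithmetic Complexity Model}

Time is counted in bit operations. Fix $\omega\in(2,3]$ such that two $t\times t$ matrices with $\beta$-bit integer entries can be multiplied in time $t^\omega\beta\log^{O(1)}(t\beta)$. Any $\omega$ above the exponent of matrix multiplication in characteristic zero qualifies. Matrix products over $\Z/q\Z$ and over small extensions of prime fields reduce to integer products. In procedures over such rings we count them as $t^\omega$ steps.

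Fix a small $\varepsilon>0$ and a power of two $n\in[2m,4m)$. Choose powers of two
\[
\lambda\asymp n^{\varepsilon/3},\qquad u\asymp n^{1/(\omega-1)},\qquad s\asymp n^{(2\omega-3)/(\omega-1)^2},
\]
and put $H=\lambda n$ and $T(t)=t^{\omega-1}H$. For large $n$ we have $u\le s\le n$ and
\begin{equation}\label{eq:balance}
n^2/u\asymp n\,u^{\omega-2}\asymp s^{\omega-1}\ge n,\qquad (n/s)\,T(s)\asymp\lambda n^\theta .
\end{equation}
The notation $\tO$ hides powers of $\log n$, which may depend on $\varepsilon$.

\emph{With high probability} (w.h.p.) means with failure probability at most $n^{-c}$, for a constant $c$ of our choice. Random integers are uniform in $[0,L)$, where $L$ is a sufficiently large fixed power of $n$. Only polynomially many events occur, so union bounds are left implicit, and all algorithmic statements hold w.h.p. We also draw one random prime $\ell\in[L,2L]$. It serves only to compute quantities that are defined independently of it. Therefore w.h.p.\ it divides none of the polynomially many nonzero determinants and denominators, each of polynomial bit size, that we meet.

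We use the following known results.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}[(a)]
\item \textup{(\cite[Section 4]{EGGSV}; see \cite[Theorem 4.2]{Gie26}.)} Over a field with at least $n^2$ elements, let $A$ be nonsingular of order at most $n$, and let $x\mapsto Ax$ cost $\tO(n)$ steps. If $Y$ has $u$ columns, then $A^{-1}Y$ can be computed in $\tO(n^2+nu^{\omega-1})=\tO(n^2)$ steps.
\item \textup{(\cite{Sto}; \cite[Section 3]{BLS}.)} Let $A$ be a nonsingular integer matrix of order $t$ with $\beta$-bit entries. Then $\det A$ can be computed in time $\tO(t^\omega\beta)$. So can $A^{-1}Y\bmod\ell^k$, if $\ell\nmid\det A$, the matrix $Y$ has $\rho\le t$ columns, and $\rho k=\tO(t\beta)$.
\item \textup{(\cite{DPS}.)} For a $t\times r$ matrix over a field, $r\le t$, Gaussian elimination gives the pivot sets of all column prefixes in $O(tr^{\omega-1})$ steps.
\item \textup{(\cite{Ber}.)} Given a list of positive integers, one can compute in quasi-linear time a \emph{coprime base}: pairwise coprime integers greater than $1$, with an expression of each input as a product of their powers.
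\item \textup{(\cite[Theorem 1.3]{Tro}.)} One can draw a $\tO(\rho)\times t$ matrix $\Phi$ with entries in $\{0,\pm1\}$ such that, for any fixed $\rho$-dimensional subspace of $\R^t$, w.h.p.\ $\|\Phi x\|\ge\|x\|$ on that subspace. Both $\Phi$ and $\Phi^\tr$ can be applied with $\tO(t)$ additions and subtractions.
\end{enumerate}
\end{theorem}

For (e), stack $O(\log n)$ independent subsampled randomized Hadamard transforms, scaled to have entries $\pm1$. Use the identity if one transform would need more than $t$ rows.

We call an integer matrix \emph{fast} if its norm is $n^{O(1)}$ and if it and its transpose can be applied to a vector, over any commutative ring, in $\tO(t)$ operations, where $t$ is its larger dimension.

\subsection{Random Sketches}

A \emph{sketch} is an integer matrix whose first row is random and whose other rows form an independent random Toeplitz matrix; compare~\cite{KS}. Sketches are fast, and their top left submatrices are sketches.

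\begin{lemma}\label{lem:sketch}
Let $K\subseteq\F_p^t$ be a subspace of dimension $r$, where $p$ is any prime and $t\le n^{O(1)}$.
\begin{enumerate}[(1)]
\item A sketch with $r$ rows is injective on $K$ with probability at least $1/5$. For a subspace of $\Q^t$ this holds w.h.p.
\item A sketch with $r+O(\log n)$ rows is injective on $K$ w.h.p. Its rows generate w.h.p.\ any fixed quotient of $\F_p^t$ of dimension at most $r$, and any fixed finite quotient $G$ of $\Z^t$ that has $r$ generators and $\log|G|\le n^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that the random entries are uniform in $\F_p$. The image of a nonzero vector is then uniform, because each successive coordinate involves a new random entry with a nonzero coefficient. A union bound gives the injectivity in (2). For (1), the kernel in $K$ of the $r-1$ Toeplitz rows has at least $p$ elements, and fewer than $p+1$ in expectation. It is thus a line with probability at least $1-1/(p^2-p)\ge1/2$. The first row is nonzero on this line with probability at least $1/2$.

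If $p\le L^{1/3}$, each actual entry is within total variation distance $L^{-2/3}$ of uniform, which suffices. If $p>L^{1/3}$, the above shows that the determinant of the first $r$ rows on $K$ is a nonzero polynomial of degree $r$. Each residue has probability at most $2L^{-1/3}$, so this determinant is nonzero w.h.p.\ by the Schwartz--Zippel lemma. Over $\Q$, reduce $K\cap\Z^t$ modulo a large prime. The statements on quotients follow by duality, applied to $G/pG$ for each $p$ dividing $|G|$.
\end{proof}

Bounds of the next type are due to Storjohann and Yang~\cite{SY}. We include a proof whose procedure does not depend on $p$.

\begin{lemma}\label{lem:tall}
The pivot set of a $t\times r$ matrix of rank $r$ over $\F_p$ can be computed in $\tO(tr+r^\omega)$ steps.
\end{lemma}

\begin{proof}
Maintain disjoint intervals of rows that cover the pivots, together with the number $c\ge1$ of pivots in each. Halve every interval, and multiply each half by a sketch with $c+O(\log n)$ rows. Modulo all earlier rows, a half spans a space of dimension at most $c$, and w.h.p.\ its sketch spans the same space. Elimination on the resulting $\tO(r)\times r$ matrix therefore counts the pivots in each half. Discard the halves without pivots, and repeat $O(\log t)$ times.
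\end{proof}

\section{Multi-Field Persistent Homology for All Primes}

\subsection{Representation of the Diagrams}

We describe every diagram by its symmetric difference with the rational one. The following is our main result.

\begin{theorem}\label{thm:main}
Let $\theta$ be given by~\eqref{eq:theta}, and let $\varepsilon,c>0$. Given a filtered simplicial complex with $m$ simplices, a randomized algorithm computes, in $O(m^{\theta+\varepsilon})$ bit operations, the set $\cP_0$ and positive integers $Q_{ij}$ of total bit size $\tO(m^2)$ such that
\[
\cP_p=\cP_0\ \triangle\ \{(i,j): p\mid Q_{ij}\}\qquad\text{for every prime }p.
\]
The whole output is correct with probability at least $1-m^{-c}$.
\end{theorem}

\begin{corollary}
Let $q_1,\dots,q_r$ be distinct primes with product $Q$. The set $\cP_0$ and all the sets $\cP_{q_k}\triangle\cP_0$ can be listed in time $O(m^{\theta+\varepsilon})+(\log Q)^{1+o(1)}$.
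\end{corollary}

\begin{proof}
Compute a coprime base of the $q_k$ and the $Q_{ij}$. Each $q_k$ belongs to it.
\end{proof}

In the encoding of~\cite{BM}, the pair $(i,j)$ carries the label $Q/\gcd(Q,Q_{ij})$ if it lies in $\cP_0$, and $\gcd(Q,Q_{ij})$ otherwise.

\subsection{Comparison with the Rational Diagram}\label{sec:compare}

Consider the fast unimodular matrix of order $n$
\[
M=\begin{pmatrix}\partial&\Id\\ \Id&0\end{pmatrix}\oplus\Id_{n-2m}.
\]
In the order $\prec$, the rows of $\partial$ come first, from bottom to top. Let $M_j$ consist of the first $j$ columns of $M$, and let $I_j(p)$ be its pivot set in characteristic $p$. These sets increase with $j$, and $|I_j(p)|=j$. For $j\le m$ and a row $i$ of $\partial$, we have $(i,j)\in\cP_p$ if and only if $I_j(p)\setminus I_{j-1}(p)=\{i\}$.

We now renumber the rows, keeping the order $\prec$ attached to them, so that $I_j(0)=[j]$ for all $j$. The word ``earlier'' always refers to $\prec$. Put
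\[
A_j=M[[j],[j]],\qquad \Delta_j=|\det A_j|,\qquad d_j(p)=|[j]\setminus I_j(p)|.
\]
The $\Delta_j$ are nonzero and have $\tO(n)$ bits.

For an interval $\nu=(a,b]$, list its elements as $i_1\succ\dots\succ i_t$. Let $g_l$ be the gcd of the maximal minors of $A_b$ with rows $i_1,\dots,i_l$ deleted, with the value $1$ if no row remains. Define $h_{\nu,i_l}=g_{l-1}/g_l$.

\begin{lemma}\label{lem:suspect}
The $h_{\nu,i}$, $i\in\nu$, are integers whose product divides $\Delta_b$. If row $i\in\nu$ of $M_b$ is congruent, modulo an integer $q$, to an integer combination of earlier rows of $M_b$, then $q\mid h_{\nu,i}$.
\end{lemma}

\begin{proof}
Let $K_l\subseteq\Z^b$ be the kernel of the rows that remain after $l$ deletions. It is a saturated lattice of rank $l$. A unimodular change of columns brings these rows to the form $(G\ \ 0)$ with $|\det G|=g_l$. Hence appending any $l$ integer rows $R$ to them gives a matrix of determinant
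\begin{equation}\label{eq:gl}
\pm\, g_l\,\det(R|_{K_l}).
\end{equation}
The same form shows that row $i_l$ maps $K_l$ onto $(g_{l-1}/g_l)\Z$. Since $g_0=\Delta_b$, the first claim follows.

As $I_b(0)=[b]$, every row of $M_b$ earlier than $i_l$ is a rational combination of rows of $A_b$ earlier than $i_l$. None of the latter has been deleted, so it vanishes on $K_l$. Under the hypothesis for $i=i_l$, row $i_l$ therefore maps $K_l$ into $q\Z$.
\end{proof}

Call $i\in\nu$ \emph{suspect at $p$} if $p\mid h_{\nu,i}$, and let $\sigma_\nu(p)$ be the number of suspect rows. By the lemma, every row of $\nu$ that is not suspect belongs to $I_b(p)$. Consequently, if $(j_0,j]$ is a disjoint union of intervals $\mu$, then
\begin{equation}\label{eq:drift}
d_j\le d_{j_0}+\sum_\mu\sigma_\mu .
\end{equation}
Taking $\nu=(0,j]$ also shows that $I_j(p)=[j]$ when $p\nmid\Delta_j$.

\begin{lemma}\label{lem:rational}
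The renumbering, and hence $\cP_0$, can be computed in time $\tO(n^\theta)$.
\end{lemma}

\begin{proof}
W.h.p.\ $I_j(\ell)=I_j(0)$ for all $j$, so we work modulo $\ell$. Given $I=I_a(\ell)$, let $\nu=(a,a+s]$ and form the $n\times s$ matrix $M[\,\cdot\,,\nu]-M_a\,M[I,[a]]^{-1}M[I,\nu]$. By Lemma~\ref{lem:piv}, its column prefixes have the pivot sets $I_j(\ell)\setminus I$, $j\in\nu$. By Theorem~\ref{thm:known}(a,c), each of the $n/s$ rounds takes time $\tO(sn^2/u+ns^{\omega-1})=\tO(ns^{\omega-1})$.
\end{proof}

\section{Exact Elimination over the Rationals}\label{sec:exact}

In this section $M$ may be any fast matrix of order $n$ with nonzero leading principal minors, and with any order on its rows.

\subsection{Compact Representations of Rational Matrices}

A Schur complement of order $t$ in $M$ may need about $t^2n$ bits when written out. We use representations with $\tO(tH)$ bits instead.

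\begin{definition}
Let $X$ be a rational matrix.
\begin{enumerate}[(i)]
\item A \emph{$t$-realization} of $X$ is an expression $X=CA^{-1}C'$ by explicit integer matrices with dimensions $\tO(t)$ and entries of $\tO(H/t)$ bits.
\item A \emph{$\rho$-lift} of $X$ is a computation of $XY$ or $X^\tr Y$ modulo $\ell^k$, where $Y$ has $\tO(\rho)$ columns and $k=\tO(H/\rho)$.
\item Suppose $\log\|X\|\le\tO(H/\rho)$. A \emph{$\rho$-split} of $X$ is a triple $(e,U,W)$ such that $eX-UW$ is an integer matrix. Here $e$ is a positive integer of $\tO(H/\rho)$ bits, $U$ has $O(\log n)$ columns, and $\delta U$ and $W$ have integer entries in $[0,\delta)$, for a known integer $\delta$ of $\tO(H)$ bits.
\item A \emph{$\rho$-approximation} of $X$ is a positive integer $e$ of $\tO(H/\rho)$ bits together with an implicit integer matrix $F$ such that $\rank(F-eX)=\tO(\rho)$. To \emph{apply} it is to multiply $F$ or $F^\tr$ by $\tO(\rho)$ vectors, modulo an arbitrary integer of $\tO(H/\rho)$ bits.
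\end{enumerate}
\end{definition}

From $t$-realizations we obtain $t$-realizations of submatrices, sums, products and inverses in time $\tO(T(t))$. Sums and products use block diagonal and block triangular matrices, and $-X^{-1}$ is the bottom right block of the inverse of $\left(\begin{smallmatrix}A&C'\\C&0\end{smallmatrix}\right)$.

For $\rho\le t$, a block of $\tO(\rho)$ vectors with $\tO(H/\rho)$-bit entries can be \emph{cut into digits}, giving $\tO(t)$ vectors with $\tO(H/t)$-bit entries. It can thus be multiplied by $A$, $C$ or $C'$ in time $\tO(T(t))$. With Theorem~\ref{thm:known}(b), a $\rho$-lift of a $t$-realized matrix takes time $\tO(T(t))$.

A $\rho$-split is also a $\rho'$-split for $\rho'\le\rho$. If $C,C'$ are integer matrices with $\tO(H/\rho)$-bit entries, then $CXC'$ \emph{inherits} the $\rho$-split $(e,\{CU\},WC'\bmod\delta)$. Braces denote entrywise fractional parts.

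The next lemma turns products with many vectors at low precision into products with few vectors modulo a large integer.

\begin{lemma}\label{lem:digits}
Let $X$ have dimensions $\tO(t)$ and a known $\rho$-split, with $\rho\le t$. Put $F=eX-UW$. With one $\rho$-lift of $X$ and further time $\tO(tH\rho^{\omega-2})$, one can compute either of the following:
\begin{enumerate}[(1)]
\item $FY$ or $F^\tr Y$ modulo $q$, if $Y$ has $\rho'\le\tO(\rho)$ columns and $\rho'\log q=\tO(H)$;
\item a $\rho$-realization of $X$, if $t=\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a power of two $z$ with $z^\rho>\delta$ and $H/\rho\le\log z\le\tO(H/\rho)$. Expand $W=\sum_{0\le i<\rho}z^iW_i$ and $U=\sum_{l\ge1}z^{-l}U_l$ in base $z$, and put
\[
\Gamma=\sum_{i<\rho}\lfloor z^iU\rfloor W_i=\sum_{1\le l\le i<\rho}z^{i-l}U_lW_i,
\qquad
D=F+\Gamma=eX-\sum_{i<\rho}\{z^iU\}W_i .
\]
The first expression for $D$ shows that it is integral. The second shows that its entries have $\tO(H/\rho)$ bits.

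(1): Cutting $Y$ into base $z$ digits gives a matrix $Y'$ with $\tO(\rho)$ columns. All the $V_i=W_iY\bmod q$ come from one product of a $\tO(\rho)\times\tO(t)$ matrix by $Y'$, with entries of $\tO(H/\rho)$ bits. This takes time $\tO((t/\rho)\rho^\omega H/\rho)$, as allowed. Horner's rule modulo $q$ gives all the sums $V'_l=\sum_{i\ge l}z^{i-l}V_i$ in time $\tO(\rho H)$. A second product of the same cost gives $\Gamma Y\equiv\sum_lU_lV'_l \pmod q$.

The integer matrix $DY'$ is determined by its residue modulo $\ell^k$, for some $k=\tO(H/\rho)$. We compute this residue from $D=eX-UW+\Gamma$. The first term is a $\rho$-lift. The second takes time $\tO(tH)$ after reducing $U$ and $W$ modulo $\ell^k$. The third was just treated. Recombining the digits gives $DY$, and $FY=DY-\Gamma Y$. The transpose is handled in the same way.

(2): Taking $Y'=\Id$ gives $D$ explicitly. Let $N$ be the block shift matrix with $\rho$ blocks of order $O(\log n)$. Then $(\Id-zN)^{-1}$ is block triangular with blocks $z^{i-l}\Id$, and it is $\rho$-realized. Each of $\Gamma$, $\delta U$, $\delta\,\Id$ and $W$ is a product of matrices of digits with a submatrix of $(\Id-zN)^{-1}$. The closure properties now give a $\rho$-realization of
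\[
X=(e\,\Id)^{-1}\big(D-\Gamma+(\delta U)(\delta\,\Id)^{-1}W\big).\qedhere
\]
\end{proof}

\subsection{Preconditioning}

An inverse matrix need not have a split: its norm may be too large, or the matrix may have too many large invariant factors. A fast perturbation of small rank removes both obstacles. Put $\kappa=\lceil\log_2L\rceil$.

\begin{lemma}\label{lem:precond}
Let $A$ be a nonsingular integer matrix of order $t\le\tO(n)$ with $\log\|A\|=\tO(H/t)$, and let $1\le\rho\le n$. One can draw fast $t\times\tO(\rho)$ matrices $E,E'$ such that w.h.p.
\[
B=A^\tr A+EE'^\tr
\]
is nonsingular, $\log\|B^{-1}\|\le\tO(H/\rho)$, and $e\cdot\coker B$ has $\kappa$ generators for some positive integer $e$ of $\tO(H/\rho)$ bits.
\end{lemma}

We call $B$ a \emph{$\rho$-preconditioning} of $A$.

\begin{proof}
\emph{The norm.} If $\rho\ge t$, put $\Phi=\Id$. Otherwise let $K$ be spanned by eigenvectors for the $\rho$ smallest eigenvalues of $A^\tr A$, and let $\xi$ be the next eigenvalue. From $1\le\det A^\tr A\le\xi^{\rho+1}\|A\|^{2t}$ we get $\xi\ge2^{-\tO(H/\rho)}$. Take $\Phi$ from Theorem~\ref{thm:known}(e). If a unit vector $x$ is at distance at least $1/(4\|\Phi\|)$ from $K$, then $\|Ax\|^2\ge\xi/(16\|\Phi\|^2)$. If it is closer, then $\|\Phi x\|\ge1/2$. In all cases, the least eigenvalue of $P=A^\tr A+\Phi^\tr\Phi$ is at least $2^{-\tO(H/\rho)}$.

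Let $R$ be a sketch with $r=\rho+O(\log n)$ rows. If this number is at least $t$, take $R=\Id$ and $r=t$ instead. W.h.p.\ $R$ has rank $r$. Let $\Theta$ be a random Toeplitz matrix of order $r$ plus $rL\cdot\Id$, and set
\[
B=P+R^\tr\Theta R.
\]
This has the required form. Since $y^\tr\Theta y\ge0$ for all $y$, unit vectors satisfy $\|Bx\|\ge x^\tr Bx\ge x^\tr Px$. This proves the bound on $\|B^{-1}\|$.

\smallskip
\emph{Reduction to order $r$.} Let $e_1$ be the $(\rho+1)$-st largest invariant factor of $P$, or $1$ if $\rho\ge t$. Then $e_1^{\rho+1}\le\det P$, so $e_1$ has $\tO(H/\rho)$ bits. The group $e_1\coker P$ has $\rho$ generators and is a quotient of $\Z^t$ through $x\mapsto e_1x$. By Lemma~\ref{lem:sketch}(2), w.h.p.\ $e_1\Z^t\subseteq P\Z^t+R^\tr\Z^r$. The lattice on the right is unchanged if $P$ is replaced by $B$ or $B^\tr$. So there are integer matrices $J_1,\dots,J_4$ with $e_1\Id=BJ_1+R^\tr J_2=J_3B+J_4R$. Modulo integer matrices,
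\[
e_1^2B^{-1}=(J_3B+J_4R)B^{-1}(BJ_1+R^\tr J_2)\equiv J_4\,(RB^{-1}R^\tr)\,J_2 .
\]
By the Woodbury identity, $RB^{-1}R^\tr=(\Sigma+\Theta)^{-1}$ with $\Sigma=(RP^{-1}R^\tr)^{-1}$. Let the columns of $\binom{N_0}{N_1}$ be a basis of the integer points on the graph of $\Sigma$. They are independent modulo every prime, and $(\Sigma+\Theta)^{-1}=N_0(N_1+\Theta N_0)^{-1}$.

The columns of $e_1^2B^{-1}$ generate a copy of $e_1^2\coker B$ in $(\Q/\Z)^t$. By the identities above, this group is a subquotient of $\coker(N_1+\Theta N_0)$. It suffices to show that w.h.p.\ $N_1+\Theta N_0$ has corank at most $\kappa$ modulo \emph{every} prime.

\smallskip
\emph{Small primes.} Suppose that $\Theta$ is a uniform Toeplitz matrix over $\F_p$. A vector $x\ne0$ with $N_0x=0$ is never in the kernel. Any other nonzero $x$ is in the kernel with probability $p^{-r}$. The expected number of nonzero kernel vectors is thus less than $1$, and the corank exceeds $\kappa$ with probability at most $2^{-\kappa}\le1/L$. For the actual $\Theta$ we add a total variation error of at most $2rp/L$. The sum over all $p\le L^{1/3}$ is $O(rL^{-1/3})$.

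\smallskip
\emph{Large primes.} The same expectation shows that $\det(N_1+\Theta N_0)$ is a nonzero polynomial in the entries of $\Theta$ modulo every $p$. By Schwartz--Zippel, the corank is w.h.p.\ zero for the polynomially many primes $p>L^{1/3}$ that divide $\det N_0$.

For the other large primes, the corank is that of $\Sigma+\Theta$. We may assume $r\ge2$. Write $\Theta=\Theta_0+x\,\Id$, where $\Theta_0$ has zero diagonal. The discriminant of the characteristic polynomial of $\Sigma+\Theta_0$ is a nonzero polynomial in the entries of $\Theta_0$, as a large multiple of the cyclic shift shows. W.h.p.\ its value is a nonzero rational number of polynomial bit size. If $p$ does not divide its numerator, all eigenvalues are simple modulo $p$, and the corank is at most $1$ for every $x$. The remaining primes are polynomially many and do not depend on $x$. For each of them, $-x$ is an eigenvalue with probability at most $2rL^{-1/3}$.
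\end{proof}

\begin{lemma}\label{lem:split}
For $B$ as in Lemma~\ref{lem:precond}, a $\rho$-split of $B^{-1}$ can be computed with two $1$-lifts of $B^{-1}$ and further time $\tO(tH)$.
\end{lemma}

\begin{proof}
Identify $G=\coker B$ with the subgroup of $(\Q/\Z)^t$ generated by the columns of $B^{-1}$. Let $e$ be its $(\kappa+1)$-st largest invariant factor, or $1$ if there is none. It is the least positive integer for which $eG$ has $\kappa$ generators, so it has $\tO(H/\rho)$ bits.

Draw sketches $Y,Z$ with $\kappa+O(\log n)$ rows. The entries of $B^{-1}Y^\tr$ and $ZB^{-1}$ have $\tO(H)$ bits. We obtain them exactly from two $1$-lifts by rational reconstruction. The columns of $B^{-1}Y^\tr$ generate a subgroup $G_1\subseteq G$. The rows of $Z$ define characters of $G$, and every character comes from an integer row vector. So Lemma~\ref{lem:sketch}(2) applies to quotients of $G$ and to duals of its subgroups.

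Let $G_0$ be the sum of the $\kappa+1$ largest cyclic factors of $G$. W.h.p.\ $G_1$ projects onto $G_0$, and hence contains a copy of it, and $Z$ is injective on this copy. The group $ZG_1$ is then a subquotient of $G$ containing $G_0$, so its $(\kappa+1)$-st largest invariant factor is $e$. We find $e$ by a Smith form computation on $ZB^{-1}Y^\tr$, which has order $O(\log n)$.

Put $U=\{eB^{-1}Y^\tr\}$, with common denominator $\delta$. W.h.p.\ the columns of $U$ generate $eG$, and $Z$ is injective on $eG$. The congruence $ZUW\equiv eZB^{-1}$ modulo $\Z$ then has an integer solution $W$, and every solution satisfies $UW\equiv eB^{-1}$. Each column of $W$ is found, modulo $\delta$, from a system of order $O(\log n)$ in time $\tO(H)$.
\end{proof}

\subsection{Dense and Sparse Inverses}

\begin{proposition}\label{prop:dense}
Let $X$ have a known $t$-realization, and let $\rho\le t$. In time $\tO(T(t))$ one can
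\begin{enumerate}[(1)]
\item compute a $\rho$-realization of $X$, if $X$ has dimensions $\tO(\rho)$;
\item construct and apply a $\rho$-approximation of $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $X=CA^{-1}C'=C(A^\tr A)^{-1}A^\tr C'$. Let $B=A^\tr A+EE'^\tr$ be a $\rho$-preconditioning of $A$. Lifts of $B^{-1}$ take time $\tO(T(t))$, so Lemma~\ref{lem:split} gives a $\rho$-split $(e,U,W)$ of $B^{-1}$. We have
\begin{equation}\label{eq:woodbury}
(B-EE'^\tr)^{-1}=B^{-1}+B^{-1}E\,(\Id-E'^\tr B^{-1}E)^{-1}E'^\tr B^{-1}.
\end{equation}
For (1), the matrix $\binom{C}{E'^\tr}B^{-1}(A^\tr C'\ \ E)$ has dimensions $\tO(\rho)$ and inherits a $\rho$-split. Lemma~\ref{lem:digits}(2) gives it a $\rho$-realization, and~\eqref{eq:woodbury} expresses $X$ in its four blocks. For (2), take $F=C(eB^{-1}-UW)A^\tr C'$. By~\eqref{eq:woodbury}, $F-eX$ has rank $\tO(\rho)$. We apply $F$ by Lemma~\ref{lem:digits}(1).
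\end{proof}

For matrices of order $n$ we cannot afford Theorem~\ref{thm:known}(b). Instead, each split supplies the lifts needed to compute the next one.

\begin{proposition}\label{prop:sparse}
After a precomputation of time $\tO((n/s)T(s))$, each of the following takes time $\tO(T(s))$, for any multiple $j$ of $s$ and $\bar A_j=A_j\oplus\Id_{n-j}$:
\begin{enumerate}[(1)]
\item computing an $s$-realization of $C\bar A_j^{-1}C'$, for fast $n\times\tO(s)$ matrices $C^\tr$ and $C'$;
\item constructing and applying a $\rho$-approximation of $A_j^{-1}$, for $\rho\le u$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be a fast nonsingular matrix of order $n$, with a known $s$-split $(e,U,W)$ of $B^{-1}$. Call $B'$ a \emph{neighbour} of $B$ if it is nonsingular and $B'=B-EE'^\tr$ with fast $n\times\tO(s)$ matrices $E,E'$. We claim that time $\tO(T(s))$ suffices both for an $s$-realization of $CB'^{-1}C'$ and for a $\rho$-lift of $B'^{-1}$ with $\rho\le u$.

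First let $u\le\rho\le s$. Dixon's method~\cite{Dix} computes a $\rho$-lift of $B^{-1}$ one $\ell$-adic digit at a time, with residuals of $O(\log n)$ bits. There are $\tO(H/\rho)$ rounds, and each uses Theorem~\ref{thm:known}(a) $\tO(\rho/u)$ times. The total time is $\tO(Hn^2/u)=\tO(T(s))$.

Next let $\rho\le u$, and write $B^{-1}=e^{-1}(F+UW)$. Use Lemma~\ref{lem:digits}(1) for the split regarded as a $u$-split, with $q$ a power of $\ell$. It gives a $\rho$-lift of $B^{-1}$ from one $u$-lift and time $\tO(nHu^{\omega-2})=\tO(T(s))$.

The matrix $\binom{C}{E'^\tr}B^{-1}(C'\ \ E)$ inherits an $s$-split, in time $\tO(nH)$. One $s$-lift and Lemma~\ref{lem:digits}(2) give it an $s$-realization. Formula~\eqref{eq:woodbury} then gives an $s$-realization of $CB'^{-1}C'$. The same formula reduces a $\rho$-lift of $B'^{-1}$ to fast products, $\rho$-lifts of $B^{-1}$, and a $\rho$-lift of the $s$-realized matrix $(\Id-E'^\tr B^{-1}E)^{-1}$. This proves the claim.

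Put $B_0=\Id$, which has a trivial split. For $j=s,2s,\dots,n$, let $B_j$ be an $s$-preconditioning of $\bar A_j$. The difference $V=\bar A_{j+s}-\bar A_j$ is fast and supported on $s$ rows and $s$ columns, and
\[
\bar A_{j+s}^\tr\bar A_{j+s}-\bar A_j^\tr\bar A_j=\bar A_{j+s}^\tr V+V^\tr\bar A_j .
\]
Thus $B_{j+s}$ is a neighbour of $B_j$. The claim provides $1$-lifts of $B_{j+s}^{-1}$, and Lemma~\ref{lem:split} turns them into an $s$-split. This split is explicit, and its size bounds depend only on $B_{j+s}$. Costs therefore do not accumulate from one step to the next, and all the splits are found in the stated time.

Now (1) follows from the claim for the neighbour $\bar A_j^\tr\bar A_j$ of $B_j$, with $\bar A_j^\tr C'$ in place of $C'$. For (2), a $\rho$-preconditioning $B'$ of $\bar A_j$ is also a neighbour of $B_j$. The claim and Lemma~\ref{lem:split} give a $\rho$-split $(e',U',W')$ of $B'^{-1}$. Take the leading $j\times j$ block of $(e'B'^{-1}-U'W')\bar A_j^\tr$. By Lemma~\ref{lem:digits}(1), applying it takes a $\rho$-lift of $B'^{-1}$ and time $\tO(nH\rho^{\omega-2})\le\tO(T(s))$.
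\end{proof}

\subsection{The Tree of Schur Complements}

Consider the following tree of intervals. The root is $(0,n]$, and its children are the $n/s$ consecutive intervals of length $s$. Any other node of length $t>1$ is cut into $\min(\lambda,t)$ equal children. The depth is bounded in terms of $\varepsilon$, so a polylogarithmic growth of sizes at each level is absorbed by $\tO$. Since $\omega\ge2$, the nodes below the root satisfy
\begin{equation}\label{eq:tree}
\sum_\nu\lambda\,T(|\nu|)=O\big(\lambda\,(n/s)\,T(s)\big)=O(\lambda^2n^\theta).
\end{equation}
For any interval $\nu=(a,b]$, let $S_\nu=M[\nu,\nu]-M[\nu,[a]]\,A_a^{-1}M[[a],\nu]$.

\begin{proposition}\label{prop:tree}
In time $\tO(\lambda^2n^\theta)$ one can compute all leading principal minors of $M$ and, for every node $\nu$ below the root, a $|\nu|$-realization of $S_\nu$ and the integers $h_{\nu,i}$.
\end{proposition}

\begin{proof}
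Draw $O(\log n)$ independent $s\times n$ sketches $R$. For each of them and each node $\nu=(a,b]$ of length $t\le s$, put
\[
R_\nu=R[[t],\nu]-R[[t],[a]]\,A_a^{-1}M[[a],\nu].
\]
Let $\widehat S_\nu$ be $S_\nu$ with all the $R_\nu$ stacked below it. For the children of the root, Proposition~\ref{prop:sparse}(1) gives an $s$-realization of $\widehat S_\nu$. If $\mu$ is a child of $\nu$, then $\widehat S_\mu$ is a Schur complement in a submatrix of $\widehat S_\nu$. The closure properties and Proposition~\ref{prop:dense}(1) give it a $|\mu|$-realization in time $\tO(T(|\nu|))$. At a leaf we evaluate the realization exactly, and obtain $S_{(j-1,j]}=\det A_j/\det A_{j-1}$. Successive products give the minors.

Applied to any $t\times t$ matrix with a $t$-realization and nonzero leading minors, the same descent computes these minors in time $\tO(\lambda T(t))$. We use it for
\[
R_\nu S_\nu^{-1}=\big(R[[t],[b]]\,A_b^{-1}\big)[\,\cdot\,,\nu],
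\]
with the columns in the order $i_1,\dots,i_t$ of Section~\ref{sec:compare}. Its $l$-th leading minor, times $\det A_b$, is the determinant of $A_b$ with rows $i_1,\dots,i_l$ replaced by $R[[l],[b]]$. By~\eqref{eq:gl} and Lemma~\ref{lem:sketch}(1), this is w.h.p.\ a nonzero multiple of $g_l$. Moreover, the cofactor is prime to any given $p$ with probability at least $1/5$. As $\Delta_b$ has $\tO(n)$ prime divisors, the gcd of $\Delta_b$ and of these $O(\log n)$ multiples is w.h.p.\ $g_l$. The total time follows from~\eqref{eq:tree}.
\end{proof}

\section{Simultaneous Matrix Operations Modulo All Primes}

\subsection{Families and Weights}

A \emph{family} assigns to each prime $p$ some index sets and matrices over $\F_p$. A \emph{stored} family is a list of pairwise coprime integers $q>1$, called \emph{cells}. Each cell carries index sets and residues modulo $q$ that are correct for all $p\mid q$. The other primes take a default value. Cells need not be prime or squarefree.

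\begin{definition}
A \emph{weight} is a function $w$ from the primes to the nonnegative integers, together with a \emph{certificate}. This is a known list of positive integers $c_1,c_2,c_4,\dots$ such that $\log c_\rho=\tO(H/\rho)$, and such that $w(p)\ge\rho$ implies $p\mid c_\rho$.
\end{definition}

The values of $w$ need not be known. The sum of two weights is a weight, and so is any function bounded by a polylogarithmic multiple of a weight. If $h_1,h_2,\dots$ are known positive integers of total bit size $\tO(H)$, then $p\mapsto\#\{i:p\mid h_i\}$ is a weight. Indeed, let $c_\rho$ be the product of the elements of a coprime base that divide at least $\rho$ of the $h_i$. Then $c_\rho^{\,\rho}$ divides $\prod_ih_i$.

The following is an integer version of directed evaluation, due to van der Hoeven and Lecerf~\cite{HL}.

\begin{lemma}\label{lem:simul}
Consider a procedure that uses index operations, random integers, and arithmetic, zero tests and matrix products over $\F_p$. Suppose that it takes at most $\tau\,w(p)$ steps, for a weight $w$, and that its inputs are stored families of total bit size $\tO(\tau H)$. Then its outputs for all primes can be computed, as a stored family, in time $\tO(\tau H)$.
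\end{lemma}

\begin{proof}
Compute a coprime base of the input cells and the certificate, and reduce the inputs to it by remainder trees. Group the base elements by the largest $\rho$ for which they divide $c_\rho$, ignoring those that divide none. The product of a group divides $c_\rho$, and $w<2\rho$ on it. It is therefore enough to simulate $k$ steps on a cell $q$ in time $\tO(k\log q)$.

Fix the random choices and compute modulo $q$. At a zero test on $x$, write $q=q_0q_1$ with $q_0=\gcd(q,x^{\lceil\log_2q\rceil})$. These factors are coprime. The element $x$ vanishes modulo every prime divisor of $q_0$ and is a unit modulo $q_1$. Continue with the larger factor, and set the other aside. At the end, restart on the factors greater than $1$ that were set aside, reducing the inputs by a remainder tree. They are pairwise coprime divisors of the initial $q$, each at most $\sqrt q$. So there are $O(\log n)$ generations of restarts, each of cost $\tO(k\log q)$.
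\end{proof}

\subsection{Corrections of Small Rank}

\begin{definition}
A family of matrices $(X_p)$ \emph{shadows} a rational matrix $X$ if there is a weight $w$ such that each $X_p$ has a preimage $\widetilde X$ over $\Z_{(p)}$ with $\rank(\widetilde X-X)\le w(p)$.

A family $(X_p)$ of dimensions $\tO(t)$ is \emph{$t$-accessible} if all products $X_pY_p$, or all products $X_p^\tr Y_p$, can be computed in time $\tO(T(t))$ for any stored family $(Y_p)$ whose number of columns is bounded by a weight and by $\tO(t)$.
\end{definition}

Shadowing is preserved by submatrices, sums and products, and by changes to $X_p$ whose rank is bounded by a weight. If $X$ and all $X_p$ are nonsingular, it is preserved by inversion, since $\widetilde X^{-1}-X^{-1}=\widetilde X^{-1}(X-\widetilde X)X^{-1}$. Rank cannot increase under reduction modulo $p$. Hence the rank of the difference of two shadows of $X$ is a weight.

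The reductions of an explicit integer matrix of dimensions $\tO(t)$ with $\tO(H/t)$-bit entries are $t$-accessible. To see this, merge each group of cells in the proof of Lemma~\ref{lem:simul} by Chinese remaindering, cut into digits, multiply, and reduce.

\begin{lemma}\label{lem:solve}
Let $X$ be a nonsingular rational matrix and $(X_p)$ a family. Assume one of the following.
\begin{enumerate}
\item[\textup{(D)}] $X$ has a known $t$-realization, and $(X_p)$ is a $t$-accessible shadow of $X$.
\item[\textup{(S)}] $t=s$ and $X=A_j$ with $s\mid j$. The matrix $X_p$ arises from $A_j$ by replacing some rows, listed in a stored family, by other rows of $M_j$ or by zero. Their number is bounded by a weight, and the rows not replaced by zero are independent modulo $p$.
\end{enumerate}
Then in time $\tO(T(t))$ one can compute bases of all the kernels $\ker X_p$, and their dimension is a weight. If all $X_p$ are nonsingular, one can compute all $X_p^{-1}Y_p$, or all $(X_p^\tr)^{-1}Y_p$, in the same time. Here the number of columns of $Y_p$ is bounded by a weight, and in case \textup{(D)} also by $\tO(t)$.
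\end{lemma}

\begin{proof}
Choose a weight $w$ that bounds the number of right-hand sides, and also the rank in the definition of a shadow, or the number of replaced rows. Arrange that $w(p)\ge1$ if $p$ divides the numerator of $\det X$. This determinant is available from Theorem~\ref{thm:known}(b) or Proposition~\ref{prop:tree}. Primes with $w(p)=0$ then need no work.

Propositions~\ref{prop:dense} and~\ref{prop:sparse} give $\rho$-approximations $(e_\rho,F_\rho)$ of $X^{-1}$ for all powers of two $\rho\le t$ in case (D), and $\rho\le u$ in case (S). In case (D) we take $e_t=1$ and $F_t=0$. The \emph{level} of a prime with $w(p)\ge1$ is the least such $\rho$ with $p\nmid e_\rho$ and $\rho\ge w(p)$. In case (D), we cap the level at $t$. In case (S), if there is no such $\rho$, we call $p$ \emph{heavy} and give it the level $\max(w(p),2u)$. A level of at least $\rho\ge2$ implies $w(p)>\rho/2$ or $p\mid e_{\rho/2}$. So the level is a weight. The algorithm uses for $w$ the upper bound given by its certificate, and separates the levels with a coprime base.

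\smallskip
\emph{Primes that are not heavy.} Let $p$ have level $\rho$, and put $F=e_\rho^{-1}F_\rho\bmod p$. The matrix $N=\Id-FX_p$ has rank $\tO(\rho)$, because its preimage $\Id-e_\rho^{-1}F_\rho\widetilde X$ does. For a sketch $R$ with $\tO(\rho)$ rows, the columns of $V=NR^\tr$ span the image of $N$ w.h.p. If $X_px=y$, then $x=Fy+Nx$. The solutions of $X_px=y$ are therefore exactly the vectors
\[
x=Fy+Vv\qquad\text{with}\qquad (X_pV)\,v=y-X_pFy .
\]
Taking $y=0$ gives the kernel. This uses a bounded number of products of $F$ and $X_p$ with $\tO(\rho)$ vectors, and elimination on matrices with $\tO(\rho)$ columns. The cells of level $\rho$ have a product of $\tO(H/\rho)$ bits. After Chinese remaindering, one application of the approximation thus serves all of them. The elimination takes $\tO(t\rho^{\omega-1})$ steps in case (D), and $\tO(n\rho^{\omega-1})$ steps in case (S). Both are $\tO(t^{\omega-1}\rho)$, by~\eqref{eq:balance}, so Lemma~\ref{lem:simul} applies.

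\smallskip
\emph{Heavy primes.} We use Theorem~\ref{thm:known}(a) directly on $X_p$, in batches of $u$ vectors. To find a kernel, replace the zero rows by a sketch and solve for the corresponding unit vectors. This succeeds with probability bounded below, by Lemma~\ref{lem:sketch}(1). We make $O(\log n)$ attempts and check each result. At level $\rho$ the number of steps is $\tO(\rho n^2/u)=\tO(s^{\omega-1}\rho)$.

The heavy primes below $n^2$ are found explicitly, by a sieve and a remainder tree, in time $\tO(n^2)$. We treat each of them in an extension field of degree $O(\log n)$. The others are handled by Lemma~\ref{lem:simul}. All these arguments also apply to transposes.
\end{proof}

\begin{lemma}\label{lem:access}
Let $X$ have a known $t$-realization, and let $(X_p)$ shadow $X$. Then $(X_p)$ can be made $t$-accessible in time $\tO(T(t))$, using one family of products $X_pY_p$ and one family of products $X_p^\tr Y'_p$. Their numbers of columns are bounded by a weight and by $\tO(t)$.
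\end{lemma}

\begin{proof}
Let $X=CA^{-1}C'$. By Lemma~\ref{lem:solve}(D), compute bases $K_p$ and $K'_p$ of the kernels of $A$ and $A^\tr$ modulo every $p$. Choose row sets $J,J'$ such that $K_p[J,\cdot\,]$ and $K'_p[J',\cdot\,]$ are invertible. Let $E_p$ be zero except for an identity block in rows $J'$ and columns $J$.

The matrix $A+E_p$ is nonsingular modulo $p$. Indeed, if $(A+E_p)x=0$, multiplication by $K_p'^{\,\tr}$ shows that $x$ vanishes on $J$. Then $Ax=0$, and so $x=0$. By Lemma~\ref{lem:solve}(D), the matrices $C(A+E_p)^{-1}C'$ form a $t$-accessible shadow of $X$.

The rank of $\Lambda_p=X_p-C(A+E_p)^{-1}C'$ is thus bounded by a weight, and also by $\tO(t)$. Multiplying $\Lambda_p$ by a transposed sketch gives w.h.p.\ a basis $V_p$ of its image. Choose rows $J''$ with $V_p[J'',\cdot\,]$ invertible. Then
\[
\Lambda_p=V_p\;V_p[J'',\cdot\,]^{-1}\,\Lambda_p[J'',\cdot\,],
\]
and the last factor comes from a transposed product. We store these factors, in $\tO(tH)$ bits. By Lemma~\ref{lem:simul}, computing and applying them takes time $\tO(T(t))$.
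\end{proof}

\section{Algorithm for Multi-Field Persistent Homology}\label{sec:algo}

For an interval $\nu=(a,b]$ and a prime $p$, put $I_\nu(p)=I_b(p)\setminus I_a(p)$, and define over $\F_p$
\[
S_\nu(p)=M[I_\nu(p),\nu]-M[I_\nu(p),[a]]\;M[I_a(p),[a]]^{-1}\,M[I_a(p),\nu].
\]
Its rows keep their labels and the order $\prec$. To compare it with $S_\nu$, we place its rows at the positions $\nu$ so that each $i\in I_\nu(p)\cap\nu$ is at its own position. At the root, $S_\nu(p)=M\bmod p$.

The algorithm first runs Lemma~\ref{lem:rational} and Propositions~\ref{prop:sparse} and~\ref{prop:tree}. It then goes down the tree. At a node $\nu=(a,b]$, it treats the children $\mu=(a',b']$ from left to right. For each child it performs the following steps, for all primes together.

\begin{enumerate}[\bf Step 1.]
\item Put $J=\big(I_{a'}(p)\setminus I_a(p)\big)\cup\{i\in\mu\cap I_\nu(p):p\nmid h_{\mu,i}\}$. Compute a basis $K_p$ of the kernel of $S_\nu(p)[J,(a,b']]$.
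\item Compute $I_{b'}(p)\setminus I_a(p)=J\cup\piv\big(S_\nu(p)[\,\cdot\,,(a,b']]\,K_p\big)$, and hence $I_\mu(p)$.
\item If $\nu$ is the root, compute a new certificate for $d_{b'}$.
\item Make $(S_\mu(p))$ a $|\mu|$-accessible family.
\end{enumerate}

\medskip\noindent
{\bf Correctness.} By Lemma~\ref{lem:piv}, the columns $(a,j]$ of $S_\nu(p)$ have the pivot set $I_j(p)\setminus I_a(p)$, for each $j\in\nu$. By Lemma~\ref{lem:suspect}, $J\subseteq I_{b'}(p)\setminus I_a(p)$. A second use of Lemma~\ref{lem:piv} gives the identity in Step~2. The leaf $(j-1,j]$ thus receives $I_j(p)\setminus I_{j-1}(p)$ as a stored family, with default value $\{j\}$.

For $j\le m$ and a row $i$ of $\partial$, let $Q_{ij}$ be the product of the cells of this leaf on which $(i,j)\in\cP_p\triangle\cP_0$. Each cell is used at most twice. The prime divisors of a used cell divide $\Delta_{j-1}\Delta_j$, so we may first replace it by its gcd with $\Delta_{j-1}\Delta_j$. The total size of the $Q_{ij}$ is then $\tO(m^2)$.

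\medskip\noindent
{\bf Analysis.} We show that the four steps take time $\tO(T(t))$, where $t=s$ at the root and $t=|\nu|$ otherwise.

\smallskip
\emph{Weights and shadows.} Each $\sigma_\mu$ is a weight, by Lemma~\ref{lem:suspect}. We have $d_0=0$, and Step~3 will make $d_{j_0}$ a weight for each multiple $j_0$ of $s$ in turn. For $j_0<j\le j_0+s$, the interval $(j_0,j]$ is a disjoint union of $O(\lambda)$ nodes. Their integers $h_{\mu,i}$ have total size $\tO(\lambda n)=\tO(H)$. By~\eqref{eq:drift}, $d_j$ is a weight as well.

Arrange the rows of $M[I_b(p),[b]]$ with $I_a(p)$ in the first $a$ positions, each row being at its own position when possible. This matrix differs from $A_b$ in at most $2d_a(p)+d_b(p)$ rows. Passing to Schur complements, $(S_\nu(p))$ shadows $S_\nu$. This holds for every interval $\nu$ whose endpoints have been covered above.

\smallskip
\emph{Step 1.} Complete $S_\nu(p)[J,(a,b']]$ to a square matrix $X_p$ with zero rows, keeping each $i\in J\cap(a,b']$ at its own position. An index of $(a,b']$ outside $J$ lies in $I_a(p)$, or lies in $[a']\setminus I_{a'}(p)$, or is suspect in $\mu$. So $X_p$ differs from the leading block of $S_\nu(p)$ in at most $d_a+d_{a'}+\sigma_\mu$ rows. It therefore shadows the nonsingular leading block $S_{(a,b']}$ of $S_\nu$. Lemma~\ref{lem:solve} applies, in case (S) at the root and in case (D) below it.

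\smallskip
\emph{Step 2.} The number $r$ of columns of $K_p$ is a weight. It is at most $|\mu|\le t$, since $|J|\ge a'-a$. We form the product using accessibility, or at the root using that $M$ is fast. Lemma~\ref{lem:tall} finds the pivots in $\tO(|\nu|r+r^\omega)$ steps. This is $\tO(t^{\omega-1}r)$, where at the root we use $n\le s^{\omega-1}$. Lemma~\ref{lem:simul} gives the time bound.

\smallskip
\emph{Step 3.} The inequality $d_{b'}\le d_{a'}+\sigma_\mu$ gives a provisional certificate. Iterating it $n/s$ times would make the certificates too long, so we shorten them. By Lemma~\ref{lem:solve}(S), express each row $i\in[b']\setminus I_{b'}(p)$ of $M_{b'}$ in terms of the rows $I_{b'}(p)$. Modulo $p$, only rows earlier than $i$ occur.

On a cell $q$, take integer representatives of the coefficients of these earlier rows, and subtract the resulting combination from row $i$. Replace $q$ by its gcd with all entries of all these differences. This costs $\tO(n\,d_{b'})$ operations modulo $q$ and does not change the prime divisors of $q$. Lemma~\ref{lem:suspect}, for the interval $(0,b']$, now shows that $q^{d_{b'}}$ divides $\Delta_{b'}$. Let $c_\rho$ be the product of the new cells on which $d_{b'}\ge\rho$. Then $c_\rho^{\,\rho}$ divides $\Delta_{b'}$. This is a certificate whose size does not depend on the preceding steps.

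\smallskip
\emph{Step 4.} The matrix $S_\mu(p)$ is the Schur complement of $S_{(a,a']}(p)$ in a submatrix of $S_\nu(p)$. A product with it, or with its transpose, needs a bounded number of products with $S_\nu(p)$ and one solve with $S_{(a,a']}(p)$, or with their transposes. By Lemma~\ref{lem:solve}, this takes time $\tO(T(t))$. Proposition~\ref{prop:tree} supplies a $|\mu|$-realization of $S_\mu$, and Lemma~\ref{lem:access} completes the step.

\section{Complexity Analysis and Consequences}

\subsection{Complexity of the Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The rational precomputation takes time $\tO(\lambda^2n^\theta)$. By Section~\ref{sec:algo}, the root takes time $\tO((n/s)T(s))$, and any other node $\nu$ takes time $\tO(\lambda T(|\nu|))$. By~\eqref{eq:tree}, the total is
\[
\tO(\lambda^2n^\theta)=O(m^{\theta+\varepsilon}).
\]
Each randomized step modulo $p$ is run only for the prime divisors of integers computed before its random choices are made. There are polynomially many such primes. All other primes take their default values by the lemmas above. A union bound gives the error probability.
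\end{proof}

\subsection{Inference of Torsion}

As explained in~\cite{BM}, the universal coefficient theorem recovers the number of cyclic $p$-summands of each integral homology group, at every scale, from $\cP_0$ and $\cP_p$. Theorem~\ref{thm:main} provides this for all $p$, with no upper bound on the primes. The orders of these summands are not visible over fields. At any chosen scale, they too can be computed within our time bound.

\begin{corollary}
The Smith form of a fast integer matrix of order $n$, and its determinant, can be computed w.h.p.\ in $O(n^{\theta+\varepsilon})$ bit operations. In particular, the integral homology groups of a simplicial complex with $m$ simplices can be computed w.h.p.\ in $O(m^{\theta+\varepsilon})$ bit operations.
\end{corollary}

\begin{proof}
We take gcds of minors after random preconditioning, in the spirit of~\cite{Gie01}. Let $D$ be the matrix. Its rank $r$ is given by Lemma~\ref{lem:rational} with $D$ in place of $\partial$. If $r=n$, that lemma also gives a row permutation with nonzero leading minors, and Proposition~\ref{prop:tree} gives $\det D$.

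Let $R,R'$ be sketches with $r$ rows, and let $R_k,R'_k$ be their first $k$ rows. By Lemma~\ref{lem:sketch}(1), the leading minors $\det(R_kDR_k'^{\,\tr})$, $k\le r$, are nonzero w.h.p. We compute them by applying Proposition~\ref{prop:tree} to $RDR'^\tr\oplus\Id$. The $k$-th of them is a multiple of the gcd $\delta_k$ of the $k\times k$ minors of $D$.

Fix a prime $p$, and write $D=USV$ with $S$ in Smith form and $U,V$ unimodular. With probability at least $1/5$, $R_k$ is injective modulo $p$ on the span of the first $k$ columns of $U$. The gcd of the maximal minors of $R_kD$ then has the same $p$-adic valuation as $\delta_k$. So $R_kD=GK^\tr$, where $\det G$ has this valuation and the $k$ columns of $K$ are independent modulo $p$. With probability at least $1/5$, $\det(R'_kK)$ is prime to $p$.

Only the prime divisors of the first computed minor matter. The gcd over $O(\log n)$ independent trials is therefore $\delta_k$ w.h.p. The invariant factors are the quotients $\delta_k/\delta_{k-1}$. For homology, apply this to the $O(\log m)$ boundary maps, padded with zeros.
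\end{proof}

\subsection{Discussion and Limitations}

The only property of $\K$ that we used is that $\partial$ is fast. The results hold equally for cubical complexes, and for any filtered chain complex with $\tO(m)$ nonzero incidence numbers of polynomial size.

The algorithm is Monte Carlo, and we have not implemented it. It leaves the integers $Q_{ij}$ unfactored. Listing the exceptional primes would be as hard as factoring, since $\Z/q\Z$ is the first homology group of a complex of size polynomial in $\log q$.

The natural goal beyond Theorem~\ref{thm:main} is time $O(m^{2+\varepsilon})$. Our bound reaches it if the exponent of matrix multiplication is $2$, and we do not prove it unconditionally. Each of the $n/s$ blocks at the root requires exact sparse solves, of cost about $n^{3-1/(\omega-1)}$. The exponent $\theta$ comes from balancing this cost against dense elimination inside a block.

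\appendix

\section{Notation}

\begin{itemize}
\item $m$ is the number of simplices, and $n$ is the order of the augmented matrix $M$.
\item $s$ is the block length at the root, $\lambda$ is the branching below it, and $u$ is the batch size of the sparse solver.
\item $H=\lambda n$ is the working precision, and $T(t)=t^{\omega-1}H$.
\item $L$ bounds the random integers, and $\ell$ is the lifting prime.
\item $I_j(p)$ is the pivot set of the first $j$ columns of $M$ modulo $p$, and $d_j(p)=|[j]\setminus I_j(p)|$.
\item $S_\nu$ and $S_\nu(p)$ are the Schur complements of an interval $\nu$ over $\Q$ and over $\F_p$.
\item $\sigma_\nu(p)$ is the number of $i\in\nu$ with $p\mid h_{\nu,i}$.
\end{itemize}

\end{document}
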